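\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{definition}
\newtheorem{fact}[theo]{Fact}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\Homeo}{\mathrm{Homeo}_c(\D,\omega)}
\newcommand{\Diff}{\mathrm{Diff}_c(\D,\omega)}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{An elementary proof of the simplicity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cristofaro-Gardiner, Humili\`ere and Seyfaddini answered a question of Fathi by proving that the group of compactly supported area-preserving homeomorphisms of the disc is not simple, and not even perfect. We give a short proof that uses no Floer homology, no pseudoholomorphic curves and no elliptic theory.

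For each $k$, area-preserving diffeomorphisms act on a space of twisted closed one-forms, preserving a Hermitian form which has exactly $k$ positive squares. The argument of a $k\times k$ determinant then defines a quasimorphism whose defect is bounded independently of $k$. These quasimorphisms prevent a smooth twist map from being a product of commutators of homeomorphisms.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main theorem}

Let $\D\subset\C$ be the closed unit disc, with its standard area form $\omega$ scaled to have total area $1$. We write $\Homeo$ for the group of homeomorphisms of $\D$ that preserve area and equal the identity near $\partial\D$, and $\Diff$ for the subgroup of smooth diffeomorphisms. Fathi \cite{Fa} proved that the analogous group of homeomorphisms of the $n$-ball is simple when $n\ge3$, and asked what happens when $n=2$. The expected answer, known as the {\bf simplicity conjecture}, was established in 2020.

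\begin{theo}[\cite{CGHS}]\label{thm:main}
The group $\Homeo$ is not simple.
\end{theo}

The purpose of this paper is to prove this theorem by calculus and linear algebra. The commutator subgroup of $\Homeo$ is normal, and it is non-trivial because the group is not abelian. So Theorem~\ref{thm:main} follows from the next statement, which is also due to \cite{CGHS} and is the one we prove.

\begin{theo}\label{thm:perfect}
The group $\Homeo$ is not perfect: some of its elements are not products of commutators.
\end{theo}

Apart from textbook properties of quasimorphisms, the proof quotes two classical facts. Area-preserving homeomorphisms of the disc can be approximated by smooth ones, and embedded discs of equal area are equivalent. Both are stated in Section~\ref{sec:facts}.

\subsubsection{Background}

Le Roux \cite{LR} showed that simplicity of $\Homeo$ is equivalent to a fragmentation property. Building on this, Entov, Polterovich and Py \cite{EPP} observed that the conjecture would follow from a sequence of $C^0$-continuous homogeneous quasimorphisms that detect smaller and smaller discs. The examples then available, derived from \cite{EP}, only detected discs of area at least $\frac12$.

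The original proof \cite{CGHS} uses spectral invariants from periodic Floer homology, and through them Seiberg--Witten theory. Polterovich and Shelukhin \cite{PS} gave another approach through orbifold Lagrangian Floer theory on symmetric products. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CGHMSS1} used a quantitative form of Heegaard Floer cohomology to construct a sequence of ``link'' quasimorphisms. In \cite{CGHMSS2} they deduced non-simplicity from the bound on the defects of these quasimorphisms. Edtmair \cite{Ed} removed Floer theory, working instead with Gromov's curves in $S^2\times S^2$ and neck stretching. All the proofs known to us thus rest on pseudoholomorphic curves. Jia and Webb \cite{JW} have constructed $C^0$-continuous quasimorphisms for the sphere by topological means, but theirs vanish on the twist maps used below.

\subsubsection{Relation to earlier work}

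The closest earlier work is \cite{CGHMSS1,CGHMSS2}. The three properties in Theorem~\ref{thm:qm} are modelled on those of the link quasimorphisms, and the way we deduce non-perfectness from them is a variant of the argument in \cite{CGHMSS2}. Proposition~\ref{prop:C0} and its proof adapt the fragmentation argument of \cite[Sections 2--3]{EPP}; see also \cite{LR}.

What we believe to be new is the construction in Sections~\ref{sec:form} and~\ref{sec:qm}, which takes the place of Floer theory. It was suggested by the Hermitian form preserved by the Burau representation \cite{Sq}, and by the work of Gambaudo and Ghys on braids, signatures and quasimorphisms \cite{GG1,GG2}. That form is the intersection form on the twisted cohomology of a punctured disc. As in \cite{DM,Th}, its number of positive squares is governed by the total weight of the punctures and not by how many there are. We spread this weight uniformly over the disc. Obtaining a quasimorphism from an indefinite unitary group by taking the argument of a determinant is a classical idea \cite{GW,BG}. None of the results of the papers mentioned in this paragraph is needed below.

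\subsection{Idea of the proof}

\subsubsection{Twist maps}\label{sec:twists}

We use the coordinates $\rho=|z|^2$ and $\theta=\frac1{2\pi}\arg z\in\R/\Z$, so that $\omega=d\rho\wedge d\theta$. A smooth function $\tau:[0,1]\to\R$ that vanishes near $1$ defines a {\bf twist} $T\in\Diff$, together with its {\bf Hamiltonian} $H$, by
\[
T(\rho,\theta)=(\rho,\theta+\tau(\rho)),\qquad H(\rho)=\int_\rho^1\tau(u)\,du .
\]
The number $\int_0^1H(\rho)\,d\rho$ is the Calabi invariant of $T$. We will show that if it is non-zero, for instance if $\tau\ge0$ and $\tau\not\equiv0$, then $T$ is not a product of commutators in $\Homeo$.

\subsubsection{A sequence of quasimorphisms}

A function $f$ on a group is a {\bf quasimorphism of defect at most $\Delta$} if $|f(gh)-f(g)-f(h)|\le\Delta$ for all $g,h$. It is {\bf homogeneous} if $f(g^n)=nf(g)$ for all $n\in\Z$. By a {\bf disc in $\D$} we mean a smoothly embedded closed disc in the interior of $\D$.

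\begin{theo}\label{thm:qm}
For every integer $k\ge1$ there is a homogeneous quasimorphism $f_k:\Diff\to\R$ with the following properties.
\begin{enumerate}
\item Defect: $f_k$ has defect at most $2$.
\item Small discs: $f_k(\varphi)=0$ if $\varphi$ is supported in a disc of area less than $\frac1{k+1}$.
\item Twists: if $T$ is a twist with Hamiltonian $H$, then $f_k(T)=\sum_{m=1}^kH\big(\tfrac m{k+1}\big)$.
\end{enumerate}
\end{theo}

Here is where $f_k$ comes from. Give the trivial line bundle over $\D$ a connection whose holonomy around a disc of area $a$ is $e^{2\pi i(k+1)a}$. Area-preserving diffeomorphisms act on the closed one-forms with values in this bundle, and they preserve the Hermitian form $i\int\alpha\wedge\bar\alpha$. The holonomy is trivial around the $k$ circles $\rho=\frac m{k+1}$, so a form has $k$ periods. An integration by parts shows that the Hermitian form is non-positive on forms whose periods vanish. On the other hand, it is positive on an explicit $k$-dimensional subspace.

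Taking periods of the image of this subspace attaches an invertible $k\times k$ matrix to each diffeomorphism. The argument of its determinant is additive up to an error of $k\pi$. For a twist, the matrix is diagonal with phases $-2\pi(k+1)H(\frac m{k+1})$. Dividing by $-2\pi(k+1)$ gives the formula for twists and, at the same time, a defect that does not grow with $k$.

The second ingredient links diffeomorphisms to homeomorphisms. Put $d_{C^0}(\varphi,\psi)=\max_{z\in\D}|\varphi(z)-\psi(z)|$.

\begin{prop}\label{prop:C0}
Let $a>0$, and let $f$ be a homogeneous quasimorphism on $\Diff$, of defect at most $\Delta$, that vanishes on every map supported in a disc of area less than $a$. Then there is $\varepsilon>0$ such that $|f(\varphi)|\le2\Delta$ whenever $d_{C^0}(\varphi,\id)<\varepsilon$.
\end{prop}

For $f=f_k$, the number $\varepsilon$ depends on $k$ but the bound $2\Delta=4$ does not.

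\subsubsection{Proof of Theorem~\ref{thm:perfect}}\label{sec:mainproof}

We assume Theorem~\ref{thm:qm} and Proposition~\ref{prop:C0}, which are proved below. Let $T$ be a twist with $\int_0^1H\,d\rho\ne0$, and suppose that
\[
T=[g_1,h_1]\cdots[g_N,h_N],\qquad g_j,h_j\in\Homeo .
\]
Fix $k$, and let $\varepsilon$ be given by Proposition~\ref{prop:C0} for $f_k$. Composition and inversion are continuous for $d_{C^0}$. Hence, replacing the $g_j$ and $h_j$ by close enough smooth approximations (Fact~\ref{fact:smooth}), we obtain a product $P$ of $N$ commutators of elements of $\Diff$ such that
\[
d_{C^0}(TP^{-1},\id)=d_{C^0}(T,P)<\varepsilon .
\]
Since $T$ and $P$ are both smooth, Proposition~\ref{prop:C0} gives $|f_k(TP^{-1})|\le4$. On a commutator, $|f_k|$ is at most the defect (Section~\ref{sec:qmfacts}), so $|f_k(P)|\le2N+2(N-1)$. Therefore
\begin{equation}\label{eq:bound}
\Big|\sum_{m=1}^kH\big(\tfrac m{k+1}\big)\Big|=|f_k(T)|\le|f_k(TP^{-1})|+|f_k(P)|+2\le4N+4 .
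\end{equation}
This holds for every $k$, with the same $N$. Dividing by $k+1$ and letting $k\to\infty$ gives $\int_0^1H\,d\rho=0$, a contradiction. This proves Theorem~\ref{thm:perfect}, and with it Theorem~\ref{thm:main}. \qed

\subsubsection*{Organization of the paper}

Section~\ref{sec:prelim} collects standard material. Section~\ref{sec:form} introduces the Hermitian form and proves the key inequality, Lemma~\ref{lem:negative}. Theorem~\ref{thm:qm} is proved in Section~\ref{sec:qm} and Proposition~\ref{prop:C0} in Section~\ref{sec:C0}. Section~\ref{sec:discussion} contains two further consequences and some questions; it is not needed for the main theorem.

\section{Preliminaries about area-preserving maps and quasimorphisms}\label{sec:prelim}

\subsection{Two classical facts}\label{sec:facts}

\begin{fact}[\cite{Oh,Si}; see also \cite{EPP,LR}]\label{fact:smooth}
Every element of $\Homeo$ is a uniform limit of elements of $\Diff$.
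\end{fact}

The second fact is a standard application of Moser's argument \cite{Mo}; see \cite[Proposition A.1]{AS} and \cite[Section 3]{EPP}.

\begin{fact}\label{fact:discs}
If two discs in $\D$ have the same area, then some element of $\Diff$ maps one onto the other.
\end{fact}

\subsection{Quasimorphisms}\label{sec:qmfacts}

We use the following elementary properties, for which see \cite[Section 2.2]{Ca}. If $F$ is a quasimorphism of defect at most $\Delta$, then its {\bf homogenization} $f(g)=\lim_{n\to\infty}F(g^n)/n$ exists and is homogeneous. It satisfies $|f-F|\le\Delta$, so it has defect at most $4\Delta$.

A homogeneous quasimorphism $f$ is invariant under conjugation and additive on commuting elements. Since $[g,h]=ghg^{-1}\cdot h^{-1}$, conjugation invariance shows that $|f([g,h])|$ is at most the defect of $f$.

\subsection{The action function and the Alexander isotopy}\label{sec:action}

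The one-form $\lambda=\rho\,d\theta=\frac1{2\pi}(x\,dy-y\,dx)$ and the vector field $\partial_\theta$ are smooth on all of $\D$, and $d\lambda=\omega$. For $\varphi\in\Diff$, the form $\varphi^*\lambda-\lambda$ is closed and vanishes near $\partial\D$. So there is a unique smooth function $S_\varphi$, vanishing near $\partial\D$, with
\[
dS_\varphi=\varphi^*\lambda-\lambda .
\]
By uniqueness, $S_{\varphi\psi}=S_\varphi\circ\psi+S_\psi$. If $\varphi$ is supported in $\{\rho<c\}$, then $S_\varphi=0$ on $\{\rho\ge c\}$.

Extend $\varphi$ by the identity, and $S_\varphi$ by zero, to all of $\C$. The {\bf Alexander isotopy} of $\varphi$ is
\[
\varphi_t(z)=t\,\varphi(z/t),\qquad 0<t\le1 .
\]
Each $\varphi_t$ lies in $\Diff$ and is supported in $\{\rho<t^2\}$. We have $\varphi_1=\varphi$ and $(\varphi\psi)_t=\varphi_t\psi_t$. Both $\varphi_t(z)$ and $S_{\varphi_t}(z)=t^2S_\varphi(z/t)$ are smooth in $(t,z)$.

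\section{An invariant Hermitian form and its basic properties}\label{sec:form}

In this section and the next we fix $k\ge1$ and put
\[
b=2\pi(k+1),\qquad \rho_m=\frac m{k+1}\quad(1\le m\le k),
\]
so that $b\rho_m=2\pi m$. Functions and forms on $\D$ are smooth and complex-valued. In this section they have compact support in the interior of $\D$, unless they are given by an explicit formula.

\subsection{Definition of the form}

For a function $s$ and one-forms $\alpha,\beta$, set
\[
\nabla s=ds-ib\,s\lambda,\qquad \nabla\alpha=d\alpha-ib\,\lambda\wedge\alpha,\qquad
\langle\alpha,\beta\rangle=i\int_\D\alpha\wedge\bar\beta .
\]
The pairing $\langle\cdot,\cdot\rangle$ is Hermitian, and we write $Q(\alpha)=\langle\alpha,\alpha\rangle$. Direct computation gives
\begin{equation}\label{eq:curvature}
\nabla\nabla s=-ib\,s\,\omega,\qquad d(s\bar\alpha)=\nabla s\wedge\bar\alpha+s\,\overline{\nabla\alpha}.
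\end{equation}
Our main object is the complex vector space
\[
V=\{\text{compactly supported one-forms }\alpha\text{ with }\nabla\alpha=0\}.
\]
For $\varphi\in\Diff$, define
\[
\varphi^\sharp\alpha=e^{-ibS_\varphi}\,\varphi^*\alpha .
\]

\begin{lemma}\label{lem:action}
The map $\varphi^\sharp$ preserves $V$ and $Q$, and $(\varphi\psi)^\sharp=\psi^\sharp\varphi^\sharp$.
\end{lemma}

\begin{proof}
Since $dS_\varphi+\lambda=\varphi^*\lambda$, we have $\nabla(\varphi^\sharp\alpha)=e^{-ibS_\varphi}\varphi^*(\nabla\alpha)$, so $V$ is preserved. Next, $\varphi^\sharp\alpha\wedge\overline{\varphi^\sharp\alpha}=\varphi^*(\alpha\wedge\bar\alpha)$, so $Q$ is preserved. The last claim follows from $S_{\varphi\psi}=S_\varphi\circ\psi+S_\psi$.
\end{proof}

\subsection{Forms with vanishing periods}

Define the {\bf period map} $\ell=(\ell_1,\dots,\ell_k):V\to\C^k$ by
\[
\ell_m(\alpha)=\int_{\{\rho=\rho_m\}}e^{-2\pi im\theta}\,\alpha ,
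\]
where the circle is oriented by $\partial_\theta$. The following inequality is the heart of the paper.

\begin{lemma}\label{lem:negative}
If $\alpha\in V$ and $\ell(\alpha)=0$, then $Q(\alpha)\le0$.
\end{lemma}

\begin{proof}
{\em Step 1: Integrating along circles.} Put $q=\alpha(\partial_\theta)$. We claim that there is a smooth compactly supported function $s$ with $\nabla s(\partial_\theta)=q$, that is,
\begin{equation}\label{eq:ode}
\partial_\theta s-ib\rho\,s=q .
\end{equation}
Consider the smooth compactly supported function
\[
I(z)=\int_0^1e^{-ib\rho t}\,q(e^{2\pi it}z)\,dt,\qquad\rho=|z|^2 .
\]
Integration by parts in $t$ gives $\partial_\theta I-ib\rho I=(e^{-ib\rho}-1)\,q$. So $s=I/(e^{-ib\rho}-1)$ solves \eqref{eq:ode}, provided it extends smoothly across the zeros of the denominator in the open disc. These are the circles $\{\rho=\rho_m\}$ and the origin.

Along $\{\rho=\rho_m\}$ the denominator vanishes to first order, and $I(\rho_m,\theta)=e^{2\pi im\theta}\ell_m(\alpha)=0$. Hence $s$ is smooth there.

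Near the origin the denominator is $\rho$ times a smooth non-vanishing function, so we must check that $I/\rho$ is smooth. The function $(e^{-ib\rho t}-1)/\rho$ is smooth in $(z,t)$, so it suffices to treat $\int_0^1q(e^{2\pi it}z)\,dt$ in place of $I$. Write $d\alpha=\mu\,\omega$. By Stokes' theorem and a change of variables,
\[
\int_0^1q(e^{2\pi it}z)\,dt=\int_{\{|w|\le|z|\}}d\alpha=\rho\int_{w\in\D}\mu(zw)\,\omega ,
\]
and the last integral is smooth in $z$. This proves the claim.

\medskip
{\em Step 2: The inequality.} The form $\beta=\alpha-\nabla s$ vanishes on $\partial_\theta$. Away from the origin it is therefore a multiple of $d\rho$, so $\beta\wedge\bar\beta=0$ and $Q(\beta)=0$. By \eqref{eq:curvature} and Stokes' theorem,
\[
\langle\nabla s,\alpha\rangle=-i\int_\D s\,\overline{\nabla\alpha}=0,\qquad
Q(\nabla s)=-i\int_\D s\,\overline{\nabla\nabla s}=b\int_\D|s|^2\,\omega .
\]
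Thus $0=Q(\beta)=Q(\alpha)+b\int_\D|s|^2\omega$, and $Q(\alpha)\le0$.
\end{proof}

\subsection{A positive subspace}

\begin{lemma}\label{lem:positive}
There is a linear map $p:\C^k\to V$ such that $\ell\circ p=\id$ and $Q(pv)>0$ for all $v\ne0$.
\end{lemma}

\begin{proof}
Choose bump functions $\kappa_1,\dots,\kappa_k:(0,1)\to[0,1]$ with pairwise disjoint compact supports, such that $\kappa_m=1$ near $\rho_m$ and $(\rho-\rho_m)\,\kappa_m'(\rho)\le0$ everywhere. Put
\[
\alpha_m=e^{2\pi im\theta}\big(\kappa_m(\rho)\,d\theta+i\nu_m(\rho)\,d\rho\big),\qquad
\nu_m(\rho)=\frac{\kappa_m'(\rho)}{b\,(\rho-\rho_m)} .
\]
The function $\nu_m$ is smooth because $\kappa_m'=0$ near $\rho_m$, and $\nu_m\le0$. Using $2\pi m=b\rho_m$, we compute
\[
\nabla\alpha_m=e^{2\pi im\theta}\big(\kappa_m'-b(\rho-\rho_m)\nu_m\big)\,\omega=0,\qquad
i\,\alpha_m\wedge\bar\alpha_m=-2\kappa_m\nu_m\,\omega .
\]
So $\alpha_m\in V$ and $Q(\alpha_m)>0$. The $\alpha_m$ have disjoint supports, so they are orthogonal, and $\ell_j(\alpha_m)=\delta_{jm}$. Take $pv=\sum_mv_m\alpha_m$.
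\end{proof}

\section{The quasimorphisms}\label{sec:qm}

In this section we prove Theorem~\ref{thm:qm}. Fix $p$ as in Lemma~\ref{lem:positive}, and attach to each $\varphi\in\Diff$ the $k\times k$ matrix
\[
M(\varphi)=\ell\circ\varphi^\sharp\circ p .
\]
If $\varphi$ is supported in $\{\rho<\rho_1\}$, then $\varphi^\sharp\alpha=\alpha$ on $\{\rho\ge\rho_1\}$ for every $\alpha$. Therefore
\begin{equation}\label{eq:inner}
M(\varphi)=\id\qquad\text{if $\varphi$ is supported in }\{\rho<\rho_1\}.
\end{equation}

\subsection{Approximate multiplicativity}

\begin{lemma}\label{lem:eigen}
For all $\varphi,\psi\in\Diff$, the matrix $M(\varphi)$ is invertible, and
\[
C(\varphi,\psi)=M(\psi)^{-1}M(\varphi\psi)M(\varphi)^{-1}
\]
has no eigenvalue in $(-\infty,0]$.
\end{lemma}

\begin{proof}
For $v\ne0$ we have $Q(\varphi^\sharp pv)=Q(pv)>0$, so $\ell(\varphi^\sharp pv)\ne0$ by Lemma~\ref{lem:negative}. Hence $M(\varphi)$ is invertible.

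Suppose that $C(\varphi,\psi)v=-cv$ with $v\ne0$ and $c\ge0$. Put
\[
\alpha=pv,\qquad\beta=\varphi^\sharp\,p\,M(\varphi)^{-1}v .
\]
Then $Q(\alpha)>0$, $Q(\beta)>0$ and $\ell(\alpha)=v=\ell(\beta)$. Lemma~\ref{lem:negative} gives $Q(\alpha-\beta)\le0$, that is, $2\Re\langle\alpha,\beta\rangle\ge Q(\alpha)+Q(\beta)>0$. It follows that
\[
Q(\beta+c\alpha)=Q(\beta)+2c\Re\langle\alpha,\beta\rangle+c^2Q(\alpha)>0 .
\]
On the other hand, by Lemma~\ref{lem:action},
\[
\ell\big(\psi^\sharp(\beta+c\alpha)\big)=M(\varphi\psi)M(\varphi)^{-1}v+c\,M(\psi)v=0 .
\]
So Lemma~\ref{lem:negative} gives $Q(\beta+c\alpha)=Q\big(\psi^\sharp(\beta+c\alpha)\big)\le0$, a contradiction.
\end{proof}

\subsection{Definition of $f_k$ and its defect}

Let $\varphi\in\Diff$. Along its Alexander isotopy, the function $t\mapsto\det M(\varphi_t)$ is continuous and nowhere zero on $(0,1]$. By \eqref{eq:inner} it equals $1$ when $t^2\le\rho_1$. Let $A_\varphi:(0,1]\to\R$ be the continuous choice of its argument that vanishes for small $t$, and set
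\[
F(\varphi)=-\frac1b\,A_\varphi(1).
\]

Let $\varphi,\psi\in\Diff$. Since $(\varphi\psi)_t=\varphi_t\psi_t$, the function $A_{\varphi\psi}-A_\varphi-A_\psi$ is a continuous argument of $\det C(\varphi_t,\psi_t)$ that vanishes for small $t$. By Lemma~\ref{lem:eigen}, each eigenvalue of $C(\varphi_t,\psi_t)$ has an argument in $(-\pi,\pi)$. The sum of these $k$ arguments, counted with multiplicity, is continuous in $t$ because the eigenvalues never meet $(-\infty,0]$. It is also an argument of the determinant, and it vanishes for small $t$. So the two functions agree, and at $t=1$ we get
\[
|F(\varphi\psi)-F(\varphi)-F(\psi)|\le\frac{k\pi}b<\frac12 .
\]
We define $f_k$ to be the homogenization of $F$. Its defect is at most $2$, which is the first item of Theorem~\ref{thm:qm}.

\subsection{Maps supported in small discs}

If $\varphi$ is supported in $\{\rho<\rho_1\}$, then so is $(\varphi^n)_t$ for all $n$ and $t$. By \eqref{eq:inner} we have $F(\varphi^n)=0$ for all $n$, so $f_k(\varphi)=0$. By Fact~\ref{fact:discs}, any map supported in a disc of area less than $\rho_1=\frac1{k+1}$ is conjugate to such a $\varphi$. As $f_k$ is invariant under conjugation, the second item follows.

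\subsection{Computation for twists}

Let $T$, $\tau$ and $H$ be as in Section~\ref{sec:twists}, with $\tau$ and $H$ extended by zero to $[0,\infty)$. We have $T^*\lambda-\lambda=\rho\,\tau'(\rho)\,d\rho$, so $S_T=\rho\tau+H$. On the circle $\{\rho=\rho_m\}$, the map $T$ is the rotation by $\tau(\rho_m)$. Hence, for all $\alpha\in V$,
\[
\ell_m(T^\sharp\alpha)=e^{-ibS_T(\rho_m)}\,e^{2\pi im\tau(\rho_m)}\,\ell_m(\alpha)=e^{-ibH(\rho_m)}\,\ell_m(\alpha).
\]
Thus $M(T)$ is diagonal, with entries $e^{-ibH(\rho_m)}$.

The map $T_t$ is again a twist, with Hamiltonian $t^2H(\rho/t^2)$. Applying the same formula to $T_t$ gives $A_T(t)=-b\sum_mt^2H(\rho_m/t^2)$, since this expression is continuous and vanishes for small $t$. Therefore $F(T)=\sum_mH(\rho_m)$. Finally, $T^n$ is the twist with Hamiltonian $nH$, so $f_k(T)=F(T)$. This proves the third item and completes the proof of Theorem~\ref{thm:qm}. \qed

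\section{The bound near the identity}\label{sec:C0}

It remains to prove Proposition~\ref{prop:C0}. We will write a $C^0$-small map as a product of three maps on which $f$ vanishes.

\begin{proof}[Proof of Proposition~\ref{prop:C0}]
Cut the open disc along vertical lines $\{\Re z=c_j\}$, $1\le j\le n$, into convex open pieces $W_0,\dots,W_n$, each of area less than $a$. Choose $\varepsilon>0$ so small that the strips $\{|\Re z-c_j|<4\varepsilon\}$ are pairwise disjoint and meet the open disc in sets $U_j$ of area less than $a$. Choose also $t_0\in(0,1)$ with $t_0^2<a$.

A compact subset of one of the convex sets $U_j$ or $W_j$ lies in a disc of area less than $a$. So $f$ vanishes on every map compactly supported in one of these sets. Maps with disjoint supports commute, and $f$ is additive on commuting maps. It follows that $f$ vanishes on every element of $\Diff$ that is compactly supported in $\bigsqcup_jU_j$, and on every element that is compactly supported in $\bigsqcup_jW_j$. (Such an element preserves each piece, since it is the identity near the boundary of the piece.)

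Now let $d_{C^0}(\varphi,\id)<\varepsilon$. The Alexander isotopy satisfies $d_{C^0}(\varphi_t,\id)<\varepsilon$ for all $t$. Hence the smooth isotopy
\[
u_t=\varphi_t\,\varphi_{t_0}^{-1},\qquad t_0\le t\le1,
\]
which starts at the identity, moves every point by less than $2\varepsilon$. It preserves area and is the identity on a fixed neighbourhood of $\partial\D$. So it is the flow of a time-dependent Hamiltonian $K_t$ that vanishes near $\partial\D$.

Let $\sigma$ be a smooth function of $\Re z$ that equals $1$ where $|\Re z-c_j|\le3\varepsilon$ for some $j$, and whose support lies in the union of the strips $\{|\Re z-c_j|<4\varepsilon\}$. Let $\psi_t$ be the Hamiltonian flow of $\sigma K_t$ with $\psi_{t_0}=\id$. Then $\psi_1$ is compactly supported in $\bigsqcup_jU_j$, so $f(\psi_1)=0$.

If $|\Re z-c_j|<\varepsilon$, the trajectory $u_t(z)$ stays in the open strip $\{|\Re z-c_j|<3\varepsilon\}$, where $\sigma=1$. Hence $\psi_t(z)=u_t(z)$ for all $t$. This shows that $\chi=\psi_1^{-1}u_1$ is the identity near each of the vertical lines. It is therefore compactly supported in $\bigsqcup_jW_j$, so $f(\chi)=0$.

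Lastly, $f(\varphi_{t_0})=0$ because $\varphi_{t_0}$ is supported in a disc of area $t_0^2<a$. Since $\varphi=\psi_1\,\chi\,\varphi_{t_0}$, we conclude that $|f(\varphi)|\le2\Delta$.
\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

\subsection{Infinite twists and the Calabi invariant}

The argument also recovers two other known results. The first concerns twists that may be singular at the origin. It applies in particular to the infinite twists of \cite{CGHS}.

\begin{corol}
Let $\tau:(0,1]\to[0,\infty)$ be smooth, zero near $1$ and not identically zero. Then the homeomorphism $T(\rho,\theta)=(\rho,\theta+\tau(\rho))$, with $T(0)=0$, is not a product of commutators in $\Homeo$.
\end{corol}

\begin{proof}
Put $H(\rho)=\int_\rho^1\tau$. For each $k$, the map $T$ is a uniform limit of smooth twists that agree with $T$ on $\{\rho\ge\frac1{k+1}\}$. If $T$ were a product of $N$ commutators, we could use one of these smooth twists in place of $T$ in Section~\ref{sec:mainproof}, and \eqref{eq:bound} would still hold. But $H\ge0$, and $H$ is bounded below by a positive constant near $0$. So the sums in \eqref{eq:bound} tend to infinity.
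\end{proof}

The second was proved in \cite{CGHMSS2}. For it we also quote Banyaga's theorem \cite{Ba} that the kernel of the Calabi homomorphism $\Cal:\Diff\to\R$ is the commutator subgroup of $\Diff$.

\begin{corol}
The Calabi homomorphism extends to a homomorphism $\Homeo\to\R$.
\end{corol}

\begin{proof}
Write $G=\Homeo$. Suppose that $\varphi\in\Diff$ has $\Cal(\varphi)\ne0$, and choose a twist $T$ with $\Cal(T)=\Cal(\varphi)$. Then $\varphi T^{-1}\in[G,G]$ by Banyaga's theorem, while $T\notin[G,G]$ by Section~\ref{sec:mainproof}. So $\varphi\notin[G,G]$. Thus $\Cal$ descends to the image of $\Diff$ in the abelian group $G/[G,G]$. It extends from there to all of $G/[G,G]$ because $\R$ is divisible.
\end{proof}

\subsection{Hofer geometry}

The paper \cite{CGHS} reaches its main theorem by showing that the normal subgroup of finite-energy homeomorphisms is proper. Our proof goes directly to the commutator subgroup and makes no use of Hofer's metric. It does not reprove that intermediate result, nor its consequence for hameomorphisms. This suggests the following question.

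\begin{question}
Is $f_k/k$ Lipschitz for Hofer's metric, uniformly in $k$? Does it coincide with the corresponding link quasimorphism of \cite{CGHMSS1}, when the open disc is viewed as a sphere with one point removed?
\end{question}

\subsection{Higher dimensions}

The operator $\nabla$ makes sense on a symplectic ball of any dimension $2n$, and there is a natural invariant pairing on forms of degree $n$. However, the proof of Lemma~\ref{lem:negative} uses dimension two in an essential way.

\begin{question}
Does the group of compactly supported symplectic diffeomorphisms of a ball of dimension $2n\ge4$ preserve a natural Hermitian form with a finite, non-zero number of positive squares?
\end{question}

\begin{thebibliography}{99}

\bibitem{AS} M. Akveld and D. Salamon, \emph{Loops of Lagrangian submanifolds and pseudoholomorphic discs}, Geom. Funct. Anal. 11 (2001).

\bibitem{Ba} A. Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978).

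\bibitem{BG} J. Barge and \'E. Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. 294 (1992).

\bibitem{Ca} D. Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem{CGHMSS1} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi 10 (2022); arXiv:2105.11026.

\bibitem{CGHMSS2} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces}, arXiv:2206.10749.

\bibitem{CGHS} D. Cristofaro-Gardiner, V. Humili\`ere and S. Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. (2) 199 (2024); arXiv:2001.01792.

\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).

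\bibitem{Ed} O. Edtmair, \emph{An elementary alternative to PFH spectral invariants}, arXiv:2207.12553.

\bibitem{EP} M. Entov and L. Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003); arXiv:math/0205247.

\bibitem{EPP} M. Entov, L. Polterovich and P. Py, \emph{On continuity of quasimorphisms for symplectic maps}, with an appendix by M. Khanevsky, in Perspectives in Analysis, Geometry, and Topology, Progr. Math. 296, Birkh\"auser, 2012; arXiv:0904.1397.

\bibitem{Fa} A. Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. (4) 13 (1980).

\bibitem{GG1} J.-M. Gambaudo and \'E. Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem{GG2} J.-M. Gambaudo and \'E. Ghys, \emph{Braids and signatures}, Bull. Soc. Math. France 133 (2005).

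\bibitem{GW} A. Guichardet and D. Wigner, \emph{Sur la cohomologie r\'eelle des groupes de Lie simples r\'eels}, Ann. Sci. \'Ecole Norm. Sup. (4) 11 (1978).

\bibitem{JW} Y. Jia and R. Webb, \emph{Balanced curves, quasimorphisms, and the equator conjecture}, arXiv:2511.22698.

\bibitem{LR} F. Le Roux, \emph{Simplicity of $\mathrm{Homeo}(\D^2,\partial\D^2,\mathrm{Area})$ and fragmentation of symplectic diffeomorphisms}, J. Symplectic Geom. 8 (2010); arXiv:0901.2428.

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem{Oh} Y.-G. Oh, \emph{$C^0$-coerciveness of Moser's problem and smoothing area preserving homeomorphisms}, arXiv:math/0601183.

\bibitem{PS} L. Polterovich and E. Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. 159 (2023).

\bibitem{Si} J.-C. Sikorav, \emph{Approximation of a volume-preserving homeomorphism by a volume-preserving diffeomorphism}, preprint, 2007.

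\bibitem{Sq} C. C. Squier, \emph{The Burau representation is unitary}, Proc. Amer. Math. Soc. 90 (1984).

\bibitem{Th} W. P. Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom. Topol. Monogr. 1 (1998).

\end{thebibliography}

\end{document}
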